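\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\newtheorem{remark}[theorem]{Remark}
\newenvironment{Proof}[1][.]{\begin{trivlist}\item[]\textbf{Proof#1 }}{\qed\end{trivlist}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\rmO}{\mathrm{O}}
\newcommand{\rmo}{\mathrm{o}}
\newcommand{\rmd}{\mathrm{d}}
\newcommand{\rme}{\mathrm{e}}
\newcommand{\rmi}{\mathrm{i}}
\newcommand{\eps}{\varepsilon}
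\newcommand{\dist}{\mathrm{dist}}
\renewcommand{\Re}{\mathop{\mathrm{Re}}}

\begin{document}

\begin{center}
{\Large\bfseries Reversible switching in the plane:\\[2pt]
attraction and repulsion select a hexagonal crystal}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
\noindent
We determine the ground state of a planar continuum of attracting and repelling particles just past a finite-wavelength instability. For every smooth, rapidly decaying radial interaction with Dirac repulsion and a nondegenerate critical circle, the ground state jumps from the uniform density to a hexagonal crystal of amplitude one, with a honeycomb of small vacuum bubbles. The crystal is exactly periodic and unique up to rigid motions. It minimizes the energy among densities of arbitrary period, in a parameter range that does not depend on the period. Selection rests on a sharp inequality: a solution $f\geq-1$ of the planar Helmholtz equation has mean square at most $2/3$, and the hexagonal wave is the extremal.
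\end{abstract}

\section{Motivation and Setup}

Particles that both attract and repel can pass from a uniform distribution to a fully developed pattern under an arbitrarily small change of a parameter. Scheel and Stevens \cite{SS} traced this to a vertical branch of equilibria that ends where vacuum appears, and proposed it as a mechanism for switching in cell membranes. Their analysis takes place on a circle, whose length fixes the pattern. A membrane is two-dimensional and much larger than its domains, so it has to choose the pattern by itself. We ask which pattern it chooses. We first describe the model, then the selection problem on the vertical branch, and then the main result.

\paragraph{Setup: an isotropic medium with a preferred wavelength.}
The Vlasov equation $u_t=\nabla\cdot(u\nabla V_\mu*u)$ for a density $u\geq0$ on $\R^2$ is a gradient flow for the interaction energy. We consider densities that are periodic with respect to an \emph{arbitrary} lattice, write $\langle\cdot\rangle$ for the spatial mean, and measure the energy per area relative to the uniform state,
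\begin{equation}\label{e:energy}
\cE(u)=\big\langle (u-1)\,V_\mu*(u-1)\big\rangle .
\end{equation}

\begin{hypothesis}[Dirac repulsion and a critical circle]\label{h:V}
We have $V_\mu=\delta+W_\mu$, where $W_\mu$ is a real radial Schwartz function, continuous in $\mu\sim0$ in the Schwartz topology. The Fourier multiplier satisfies $\widehat V_\mu(k)\geq-\mu$, with equality precisely for $|k|=1$, and the radial second derivative of $\widehat V_0$ at $|k|=1$ is positive.
\end{hypothesis}
The values $1$ and $-\mu$ only normalize the length scale and the parameter. An example is $\widehat V_\mu=1-(1+\mu)|k|^2\rme^{1-|k|^2}$, with contact repulsion, attraction at medium range and a weak repulsive tail. For $\mu<0$, the only minimizer is $u\equiv1$.

\paragraph{The vertical branch in the plane.}
At $\mu=0$, the vertical segment of \cite{SS} becomes the infinite-dimensional convex set of equilibria $u=1+f$, where $f$ belongs to
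\[
K=\{f\in C^\infty(\R^2):\ \Delta f+f=0,\ f\geq-1\}.
\]
It contains stripes, squares, hexagons, quasicrystals and disordered waves. On $K$ the energy equals $-\mu\langle f^2\rangle$, so the favored state has the largest variance. Fix unit vectors with $k_1+k_2+k_3=0$ and set
\[
h(x)=\tfrac23\sum_{j=1}^3\cos(k_j\cdot x),\qquad -1\leq h\leq2,\qquad \langle h^2\rangle=\tfrac23 .
\]
Its frequencies generate a lattice $\Lambda^*$, and its periods form the lattice $\Lambda$. Its minima form the honeycomb $H=\Lambda\pm z_1$, where $z_j=\frac{4\pi}3k_j$. The area per site of $H$ is $\mathfrak a=4\pi^2/\sqrt3$, and $D^2h=\frac12\mathrm{id}$ on $H$. Let $\cM_0$ be the set of rigid motions of $h$. We will see that $K$ is compact under locally uniform convergence.

\begin{theorem}[Selection on the vertical branch]\label{t:1}
Every translation-invariant probability measure on $K$ satisfies $\E f(0)^2\leq\frac23$, with equality if and only if it is supported on $\cM_0$. In particular, every nonconstant real Laplace eigenfunction on every flat two-dimensional torus satisfies
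\[
\langle f^2\rangle\leq\tfrac23(\min f)^2,
\]
with equality only for $h$, up to positive multiples and similarities of the plane.
\end{theorem}

\paragraph{The reversible phase transition.}
Our main result shows that this choice persists for $\mu>0$, without any defects or distortions.

\begin{theorem}[Exact crystallization]\label{t:2}
Assume Hypothesis \ref{h:V}. There is $\mu_0>0$ such that, for each $0<\mu<\mu_0$, there is a density $u_\mu$ of mean one with the following properties.
\begin{itemize}
\item[(i)] It has the symmetry of $h(\kappa\,\cdot)$, for some $\kappa=1+\rmO(\mu^2)$. As $\mu\to0$, we have $u_\mu(\cdot/\kappa)\to1+h$ uniformly and $\cE(u_\mu)=-\frac23\mu+\rmo(\mu)$. The vacuum consists of one asymptotically circular bubble at each site of $\kappa^{-1}H$, of radius
$\big(\frac{64\pi}{3\sqrt3}\,\mu\big)^{1/4}(1+\rmo(1))$.
\item[(ii)] Every density $0\leq u\in L^2_{\rm loc}$ of mean one, periodic with respect to any lattice, satisfies $\cE(u)\geq\cE(u_\mu)$. Equality holds if and only if $u$ is a rigid motion of $u_\mu$.
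\item[(iii)] Fix $\mu$ and let $u^\ell$ minimize $\cE$ at mean one on $\R^2/\ell\Z^2$. As $\ell\to\infty$, we have $\cE(u^\ell)\to\cE(u_\mu)$. For each $R$, the mean over $x$ of the squared $L^2(B_R(x))$-distance from $u^\ell$ to the rigid motions of $u_\mu$ tends to zero.
\end{itemize}
\end{theorem}

The ground state thus jumps by an amount of order one at the very point where the uniform state loses linear stability. The same holds for mixtures. Let $V_\mu$ be a symmetric matrix of potentials, each a multiple of $\delta$ plus a radial Schwartz function, continuous in $\mu$. Split the species into the first one and the others, $u=(u_1,u')$, and write $V_{11},V_{12},V_{21},V_{22}$ for the corresponding blocks.

\begin{corollary}[Joint clustering and sorting]\label{c:sys}
Suppose that $\widehat V_{22}$ is uniformly positive definite and that $V_{11}-V_{12}V_{22}^{-1}V_{21}$ satisfies Hypothesis \ref{h:V}. Suppose that the kernel vector $(1,e_2,e_3,\ldots)$ at $\mu=0$, $|k|=1$, has $-\frac12<e_j<1$. For small $\mu>0$, the minimizers among periodic densities with all means equal to one are then precisely the rigid motions of $u_1=u_\mu$, $u'=1-V_{22}^{-1}V_{21}(u_\mu-1)$.
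\end{corollary}

\paragraph{Comparison with prior work.}
The closest result is \cite{CCMWYS}. There the lattice is prescribed and $W_\mu$ is replaced by its lowest harmonics, and branches with fissures and with several arrangements of bubbles are constructed. Our crystal corresponds to the branch called ``triangles'', and the radius in (i) agrees with the one found there after a change of units. What is new is that this branch is the global minimizer when neither a lattice nor a symmetry is imposed. Phase transitions on a fixed torus are studied in \cite{CG}. A negative Fourier mode is known to force some pattern at high density \cite{Suto}, and resonant triads are the classical explanation for hexagons in Landau theory \cite{AM}. No expansion in the amplitude is available here, since saturation comes only from the constraint $u\geq0$.

We refer to \cite{BL} for the crystallization problem and to \cite{Theil} for point particles with a narrow potential well. Recent preprints establish universal optimality of the triangular lattice for completely monotone interactions \cite{OAI} and announce Wigner crystallization in the plane \cite{MS}. Building on the latter, \cite{Mur} obtains lattices of dilute droplets when their number is fixed or grows slowly. In these works the objects to be arranged are points or small droplets. Lamellar minimizers of isotropic interface energies are treated in \cite{Reg}. We are not aware of an earlier form of Theorem \ref{t:1} or \ref{t:2}.

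Several tools are borrowed. We use Kr\"oger's gradient comparison \cite{Kr,BQ}, Zygmund's observation that a circle has only trivial four-term relations \cite{Zyg}, and a two-point positivity test in the manner of Delsarte \cite{Del}. We also use compensated compactness \cite{Tar} and the standard bilinear $L^2$ estimate for transversal waves. As in \cite{Theil}, the first variation of the local energy is removed by choosing the optimal lattice spacing. The only numerical input is a handful of values of Bessel functions.

\section{The linear branch --- gradients and single lattices}

Let $r_0=3.8317\ldots$ be the first positive zero of $J_1$, and let $M=-1/J_0(r_0)=2.48287\ldots$. The mean of a Helmholtz solution over $\partial B_r(x)$ is $J_0(r)f(x)$. Hence $f\leq M$ for $f\in K$, and $K$ is compact in $C^\infty_{\rm loc}$.

\begin{lemma}[Gradient bound]\label{l:grad}
Every $f\in K$ satisfies $|\nabla f|^2\leq\Psi(f):=(1+f)(\frac{17}{10}-\frac23f)$.
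\end{lemma}
\begin{Proof}
We first prove Kr\"oger's comparison in our setting. The function $\Phi=MJ_0$ decreases from $M$ to $-1$ on $[0,r_0]$. For $0<t<1$, put $\rho=\Phi^{-1}(tf)$ and $q=|\nabla\rho|^2$, so that
\[
\Delta\rho=q/\rho+(q-1)\Phi(\rho)/\Phi'(\rho).
\]
The maximum of $q$ over $K\times\R^2$ is attained, is continuous in $t$, and is small for small $t$. Suppose it equals $1$ for some $t$, and take an $f$ that attains it. Near a point with $q=1$, the second derivative of $\rho$ along $\nabla\rho$ is $\rmO(|\nabla q|)$. Up to errors $\rmO(|\nabla q|+|1-q|)$, we therefore have $|D^2\rho|^2\geq\rho^{-2}$ and $\nabla\rho\cdot\nabla\Delta\rho=-\rho^{-2}$. Bochner's formula gives $\Delta q\geq-C(|\nabla q|+1-q)$, and the strong maximum principle gives $q\equiv1$. This is impossible for bounded $\rho$. Thus $q<1$ for all $t<1$.

It remains to show that $R=\Psi(\Phi)-\Phi'^2\geq0$ on $[0,r_0]$. We compute
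\[
R'=M^2J_1\,\big(G-\tfrac{31}{30M}\big),\qquad G=\tfrac13J_0+J_2,\qquad G'=\tfrac16(J_1-3J_3).
\]
The partial fraction expansion of $J_{\nu+1}/J_\nu$ shows that $J_3/J_1$ increases on $(0,r_0)$, so $G$ is unimodal. Now
\[
G(1.7)=0.41440\ldots<\tfrac{31}{30M}=0.41618\ldots<G(1.8)=0.41947\ldots .
\]
Hence $R$ has a single interior local minimum, and it lies in $(1.7,1.8)$. From $J_0(1.7)=0.397985$ and $J_1(1.7)=0.577765$ we get $R(1.7)>0.012$, and $|R'|<0.013$ from there to the minimum. Since $R(r_0)=0$, the claim follows.
\end{Proof}

We call the orbit of a unit vector under rotation by $\pi/3$ a \emph{hexad}, and write $\omega=\rme^{2\pi\rmi/3}$.

\begin{lemma}[One hexad]\label{l:one}
Let $g$ be a real trigonometric polynomial with frequencies $\pm k_j$ and minimum $g(x_0)=-m$. There are $p\in[0,m/2]$ and a choice of sign such that
\[
g(x_0\pm z_j)=-m+3p\quad(j=1,2,3),\qquad\langle g^2\rangle\leq\tfrac23\big(m^2-p(m-p)\big).
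\]
If $p=0$, then $g$ is a translate of $mh$.
\end{lemma}
\begin{Proof}
Write $k_1=\xi_1-\xi_2$, $k_2=\xi_2-\xi_3$ and $\zeta_j=\rme^{\rmi\xi_j\cdot(x-x_0)}$. Then $g=\sum_{i\neq j}Q_{ij}\bar\zeta_i\zeta_j$ with $Q_{ji}=\overline{Q_{ij}}$. Since $x_0$ is critical, the row sums are real, and we can choose a real diagonal such that $Q\mathbf 1=0$. Then $\mathrm{tr}\,Q=m$ and $\zeta^*Q\zeta=m+g\geq0$ whenever all $|\zeta_j|=1$. Three points of $\C$ in general position lie on a circle, so the vectors $\alpha\mathbf1+\beta\zeta$ are dense in $\C^3$. Hence $Q\geq0$.

In the basis $(1,\omega^{\pm1},\omega^{\mp1})/\sqrt3$ of $\mathbf1^\perp$, let $Q$ have diagonal entries $p\leq m-p$ and off-diagonal entry $b$, so that $|b|^2\leq p(m-p)$. Then $\sum Q_{ii}^2=\frac13m^2+\frac23|b|^2$, and
\[
\langle g^2\rangle=\mathrm{tr}\,Q^2-\sum Q_{ii}^2=\tfrac23m^2-2p(m-p)+\tfrac43|b|^2 .
\]
At $x_0+z_j$ and $x_0-z_j$, the vector $\zeta$ is proportional to the two basis vectors, independently of $j$. If $p=0$, then $Q$ is $m$ times the projection onto one of them.
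\end{Proof}

\section{Pattern selection --- proof of Theorem \ref{t:1}}

By ergodic decomposition, we may assume that the measure is ergodic. It suffices to show that $\E f^2=\frac23$ implies $f\in\cM_0$. Indeed, a field with larger variance could be scaled down to one with variance $\frac23$ and minimum above $-1$.

The spectral measure $\sigma$ of $f$ lives on the unit circle. The \emph{share} of a set is $\frac32$ times its $\sigma$-measure. Let $w_1\geq w_2$ be the two largest shares of hexads, possibly zero. We write
\[
Z=\Psi(f)-|\nabla f|^2\geq0,\qquad \Psi(f)=\tfrac{17}{10}+\tfrac{31}{30}f-\tfrac23f^2,\qquad \E Z=\tfrac{53}{90},
\]
and test $Z$ against nonnegative weights.

We use three facts about bounded stationary fields with compact spectrum. First, the spectrum of a product lies in the sum of the spectra. Second, by ergodicity, $\E XY=\E X\,\E Y$ if the spectra of $X$ and $\bar Y$ meet only at $0$. Third, points that carry no spectral mass can be \emph{excised}. A bump multiplier of width $\eps$ at such a point has a kernel bounded in $L^1$, so the part it removes is bounded and tends to zero in $L^2$. It then tends to zero in $L^4$, together with its derivatives.

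\begin{lemma}[Concentration]\label{l:conc}
Either $w_1>0.64$ or $w_1+w_2>0.93$.
\end{lemma}
\begin{Proof}
Cut the circle into short arcs, invariantly under rotation by $\pi/3$, with endpoints that carry no mass. Excise the endpoints, so that $f=\sum f_I$ with disjoint compact spectra. An orbit $B$ of six arcs gives a real Helmholtz field $f_B$. Three unit vectors with sum zero lie in one hexad, and four such vectors form two antipodal pairs. Moreover, $(I-I)\cap(J-J)=\{0\}$ for $J\neq\pm I$. Consequently, moments of order at most four of the fields $f_B$ and their derivatives factor as if these fields were independent. In addition, $\sum_I\E|f_I|^4\leq\E f^4$. The excision therefore causes only errors $\rmo(1)$ below, which we omit.

Let $B$ consist of the arcs $\pm I,\pm\omega I,\pm\omega^2I$, with masses $\sigma_1,\sigma_2,\sigma_3$. Put $s=\E f_B^2=2\sum\sigma_i$, $y=\sqrt{3s/2}\leq1$, and $\varrho=\sqrt{\sigma_1\sigma_2\sigma_3}\,(6/s)^{3/2}\leq1$. Cauchy--Schwarz and the inequality $\sum_{i<j}\sigma_i\sigma_j\geq\varrho s^2/12$ give
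\begin{equation}\label{e:mom}
\E f_B^3\leq12\sqrt{\sigma_1\sigma_2\sigma_3}=\tfrac23\varrho sy,\qquad
3s^2-\E f_B^4\leq6\sum\sigma_i^2\leq sy^2(1-\tfrac23\varrho).
\end{equation}
Integration by parts gives $\E f_B^{n-1}|\nabla f_B|^2=\frac1n\E f_B^{n+1}$. Hence
\begin{align*}
\E Zf_B&=\tfrac{31}{30}s-\tfrac76\E f_B^3\ \geq\ s\big(\tfrac{31}{30}-\tfrac79y\big),\\
\E Zf_B^2+\tfrac43s^2&=\tfrac{53}{90}s+\tfrac{31}{30}\E f_B^3+3s^2-\E f_B^4\ \leq\ \tfrac s{90}(53+62y+30y^2),
\end{align*}
and $\E Zf_Bf_{B'}=-\frac43ss'$ for $B\neq B'$. Expand $0\leq\E Z(1-\sum\beta_Bf_B)^2$ with $\beta_B\geq0$, and use $-\frac43\Sigma^2\leq\frac43-\frac83\Sigma$ for $\Sigma=\sum\beta_Bs_B$. We obtain
\[
0\leq173+\sum_Bs_B\big[\beta_B^2(53+62y_B+30y_B^2)-2\beta_B(213-70y_B)\big].
\]
After optimizing in $\beta_B$, the shares $w_B=y_B^2$ satisfy
\begin{equation}\label{e:F}
\sum_BF(w_B)\leq259.5,\qquad F(w)=\frac{w\,(213-70\sqrt w)^2}{53+62\sqrt w+30w}.
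\end{equation}
The function $F$ is concave on $[0,1]$. To see this, write $F=y^2\rme^{-\varphi(y)}$ with $y=\sqrt w$. Concavity means $y(\varphi'^2-\varphi'')\leq3\varphi'$. This holds because $\varphi'=\frac{140}{213-70y}+\frac{62+60y}{53+62y+30y^2}\in[1.4,2.2]$ and $-\varphi''\leq(62/53)^2$.

As the partition is refined, the two largest $w_B$ tend to $w_1$ and $w_2$. If the lemma failed, $(w_B)$ would be majorized by $(0.64+\eps,\,0.29,\,0.07-\eps)$ with $\eps$ arbitrarily small. By concavity, \eqref{e:F} would then contradict
\[
F(0.64)+F(0.29)+F(0.07)>129.5+93.7+37.0=260.2 .
\]
\end{Proof}

\paragraph{Conditioning on the leading lattice.}
Rotate so that the leading hexad is $\{\pm k_j\}$. Write $f=h_1+g$ and $g=h_2+r$, where $h_i$ is the spectral projection onto the $i$-th hexad. By ergodicity, each $h_i$ is a random translate of a fixed trigonometric polynomial. Put
\[
s_i=\E h_i^2,\qquad y_i=\sqrt{w_i},\qquad t=\E g^2=\tfrac23(1-w_1).
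\]
Let $\Pi$ be the conditional expectation onto $\Lambda$-invariant random variables. It is the spectral projection onto $\Lambda^*$, so $h_1=\Pi f\geq-1$.

A nonzero vector of $\Lambda^*$ is a sum of two unit vectors only if both lie in the leading hexad. Excising that hexad, we find
\begin{equation}\label{e:cond}
\Pi g_1=0,\qquad\Pi(g_1g_2)=\E(g_1g_2)
\end{equation}
for all bounded fields $g_1,g_2$ with spectrum on the circle and no mass on the leading hexad. We write $\E_0$ for $\Pi$, evaluated at a minimum $x_0$ of $h_1$. Let $h_1(x_0)=-m=\gamma-1$. Then $y_1\leq m\leq1$ by Lemma \ref{l:one}, and at $x_0$ we have
\begin{equation}\label{e:Z0}
Z=\Psi(-m)+\Psi'(-m)g-\tfrac23g^2-|\nabla g|^2 .
\end{equation}

\paragraph{Two competing hexads.}
We exclude the case $w_1\leq0.64$, $w_1+w_2>0.93$. Since $h_2\leq2y_2$, we have $\E_0[Z(2y_2-h_2)]\geq0$. Insert \eqref{e:Z0}, use \eqref{e:cond}, and drop the nonpositive term that is quadratic in $r$. This gives
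\begin{equation}\label{e:two}
\Psi'(-m)s_2+\tfrac{10}3y_2s_2\leq2y_2\Psi(-m)+\E_0\big[\tfrac16(\Delta+7)h_2^3\big]+\E_0\big[\tfrac43rq+\nabla r\cdot\nabla q\big].
\end{equation}
Here $q$ is the part of $h_2^2$ with frequencies of length $\sqrt3$ and $2$. We also used $\frac23h_2^3+h_2|\nabla h_2|^2=\frac16(\Delta+7)h_2^3$.

Let $\Lambda_2^*\neq\Lambda^*$ be the lattice of the second hexad. The squared lengths up to $16$ in $\Lambda^*$ are $1,3,4,7,9,12,13,16$. A vector of such a length determines the lattice, except for $7$ and $13$. The frequencies of $h_2^3$ have length at most $3$, and $\Delta+7$ annihilates those of length $\sqrt7$. By \eqref{e:mom}, the second term on the right of \eqref{e:two} therefore equals $\frac76\E h_2^3\leq\frac79y_2s_2$.

Consider the last term. Suppose first that the lattices share a vector of squared length $7$ or $13$. Then $\Lambda^*=\Z[\omega]$ and $\Lambda_2^*=(\xi/\bar\xi)\Z[\omega]$ for an Eisenstein prime $\xi$. Their sum lies in $\bar\xi^{-1}\Z[\omega]$, whose only unit vectors are the two hexads. So $r$ has no spectral mass on this sum, and the term vanishes. In all other cases $\Pi q^2=\E q^2$ and $\Pi|\nabla q|^2=\E|\nabla q|^2$. With $\sigma_i$ the masses of the modes of $h_2$, these are
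\[
2\sum\sigma_i^2+8\sum_{i<j}\sigma_i\sigma_j\leq\tfrac56s_2^2,\qquad
8\sum\sigma_i^2+24\sum_{i<j}\sigma_i\sigma_j\leq\tfrac83s_2^2 .
\]
Since $\E r^2\leq\frac23\cdot0.07$, Cauchy--Schwarz bounds the last term by $2.86\,s_2(\E r^2)^{1/2}\leq0.618\,s_2$.

Dividing \eqref{e:two} by $s_2=\frac23y_2^2$ and using $m\geq y_1$, we find
\[
0.415+\tfrac43y_1+\tfrac{23}9y_2\leq3\Psi(-y_1)/y_2 .
\]
We may replace $y_2$ by the smaller number $(0.93-y_1^2)^{1/2}$, which yields
\[
(0.415+\tfrac43y_1)\sqrt{0.93-y_1^2}-2.7234+3.1y_1-\tfrac59y_1^2\leq0,\qquad 0.6819\leq y_1\leq0.8 .
\]
The left side is concave in $y_1$, and it exceeds $0.03$ and $0.19$ at the two endpoints. This is a contradiction.

\paragraph{One dominant hexad.}
We now know that $w_1>0.64$, so $t\leq0.24$ and $\gamma\leq0.2$. Lemma \ref{l:one} and $\E_0Z\geq0$ give
\begin{equation}\label{e:t}
\tfrac23\gamma(2-\gamma)+\tfrac23p(m-p)\leq t\leq\tfrac35\Psi(-m)=\gamma(1.42-0.4\gamma).
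\end{equation}
Since $J_0(\frac{4\pi}3)=-0.378\ldots$ and $J_6(\frac{4\pi}3)=0.060\ldots$, every unit vector $k$ satisfies
\[
\tfrac13\sum_j\cos(k\cdot z_j)\leq J_0(\tfrac{4\pi}3)+2\sum_{n\geq1}|J_{6n}(\tfrac{4\pi}3)|<-\tfrac14 .
\]
Apply $\Pi$ to $(1+f(x))(1+f(x\pm z_j))\geq0$, evaluate at $x_0$, and average over $j$. By \eqref{e:cond} and Lemma \ref{l:one},
\begin{equation}\label{e:pair}
t\leq4\gamma(\gamma+3p).
\end{equation}
Suppose $\gamma>0$. From \eqref{e:t} we get $p(m-p)\leq\gamma(0.13+0.4\gamma)\leq0.21\gamma\leq0.042$. Since $m\geq0.8$ and $p\leq m/2$, this forces $p<0.06$. Thus $m-p>0.74$ and $\theta:=p/\gamma\leq0.284$. Now \eqref{e:t} and \eqref{e:pair} give
\[
(1.2+0.49\,\theta)^2\leq(t/\gamma)^2\leq4t(1+3\theta)\leq0.96\,(1+3\theta).
\]
This is false on $[0,0.284]$: the difference between the outer terms is decreasing there and exceeds $0.015$ at $0.284$. Hence $\gamma=0$. Then \eqref{e:t} gives $t=p=0$, and $f=h_1\in\cM_0$ by Lemma \ref{l:one}. The statement about tori follows by rescaling and applying the result to a uniformly distributed translate of $f$. \qed

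\section{Vacuum bubbles --- the periodic crystal}

From now on, Hypothesis \ref{h:V} holds and $\mu>0$ is small. We drop the index $\mu$ on potentials and write $[x]=(1+|x|^2)^{1/2}$.

Fix a smooth radial multiplier $T$, supported in $\frac12<|k|<\frac32$ and equal to $1$ near $|k|=1$. Then
\begin{equation}\label{e:S}
\widehat V=S^2-\mu T^2,\qquad S=\mathrm{sign}(|k|-1)\,(\widehat V+\mu T^2)^{1/2}.
\end{equation}
The multiplier $S-1$ is Schwartz and continuous in $\mu\geq0$. Since $S$ vanishes simply on the circle, a tempered solution of $Sv=0$ solves the Helmholtz equation.

Choose a smooth radial bump $\varphi\geq0$ concentrated near $|x|=r_0$, so that $\widehat\varphi<0$ on the unit circle. For small fixed $\eps$ we have $\widehat V-\eps\widehat\varphi\geq c>0$, uniformly in small $\mu$. Hence
\begin{equation}\label{e:stab}
\int w\,V*w\geq c\int w^2\qquad\text{for }w\geq0,
\end{equation}
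both in the plane and on every torus.

We now remove the mass constraint. If $u$ has mean one and $\nu=\widehat V(0)$, then $\cE(\rho u)=\nu(\rho-1)^2+\rho^2\cE(u)$. The minimum over $\rho$ is attained at $\rho=\nu/(\nu+\cE(u))$. It equals $\nu\cE(u)/(\nu+\cE(u))$, which is increasing in $\cE(u)$. Minimizers of mean one are therefore the normalized \emph{free} minimizers, that is, minimizers among all $u\geq0$. These exist on each torus by \eqref{e:stab}, and they satisfy
\begin{equation}\label{e:EL}
p:=V*(u-1)\geq0,\qquad pu=0 .
\end{equation}
Equivalently, $u=\max(\psi,0)$ and $p=\max(-\psi,0)$ with $\psi=1-W*(u-1)$.

\begin{lemma}[Bounds]\label{l:bd}
Periodic solutions $u\geq0$ of \eqref{e:EL} satisfy $\|u-1\|_{W^{1,\infty}}\leq C_0$, and all derivatives of $\psi$ are bounded. The bounds do not depend on the lattice or on small $\mu$.
\end{lemma}
\begin{Proof}
Let $\zeta=[(x-x_0)/R]^{-2}$. By \eqref{e:EL} and \eqref{e:stab},
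\[
\nu\int\zeta^2u=\int\zeta^2u\,V*u\geq(c-C/R)\int\zeta^2u^2 .
\]
For a fixed large $R$, this bounds $\|\zeta u\|_{L^2}$ uniformly in $x_0$, and hence bounds $\psi$ and its derivatives.
\end{Proof}

Let $\bar u=1+\bar f$ minimize $\cE$ among all $u\geq0$ that have the symmetry of $h(\kappa\,\cdot)$ for some $\kappa\in[0.9,1.1]$. By symmetrization of test functions, it solves \eqref{e:EL}. We write $\bar p$ and $\bar\psi$ for the associated functions, $\bar f_k$ for the Fourier coefficients, and $\bar e=\cE(\bar u)$. We set $u_\mu=\bar u/\langle\bar u\rangle$, and let $\cM_\mu$ be the set of rigid motions of $\bar f$.

\begin{lemma}[The crystal]\label{l:cry}
Theorem \ref{t:2}(i) holds. As $\mu\to0$, we have $\bar\psi\to1+h$ in $C^\infty_{\rm loc}$ and $\bar f\to h$ in $W^{1,\infty}_{\rm loc}$. On each bubble, $\bar p$ has mass $(\frac23+\rmo(1))\mathfrak a\mu$. Furthermore,
\begin{equation}\label{e:stress}
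\sum_kk\otimes\nabla\widehat V(k)\,|\bar f_k|^2=0,\qquad\langle|S\bar f|\rangle\leq C\mu .
\end{equation}
\end{lemma}
\begin{Proof}
Comparison with $1+h$ gives $\bar e\leq-\frac23\mu$. We have $\widehat V\geq c$ at all frequencies of $\bar f$ other than $\pm\kappa k_j$. Hence $\kappa\to1$, and $\bar f$ accumulates only at multiples $mh$ with $m^2\geq1$. Positivity forces $m=1$. This gives the asserted convergence, as well as
\[
\langle\bar p\rangle=\nu\langle\bar f\rangle=-\bar e=\tfrac23\mu+\rmo(\mu).
\]
Near a site, which is a critical point by symmetry, $\bar\psi=-b+(\frac14+\rmo(1))|x|^2$. The bump of $\bar p$ then has mass $(2\pi+\rmo(1))b^2$ and radius $(2+\rmo(1))\sqrt b$, which gives the radius in (i).

Optimality of $\kappa$ shows that the tensor in \eqref{e:stress} has zero trace. By symmetry it is a multiple of the identity, so it vanishes. The relation $\widehat V\bar f_k=\bar p_k=\rmO(\mu)$ gives $\bar f_k=\rmO(\mu)$ for $k\neq\pm\kappa k_j$. The vanishing trace then gives $\widehat V'(\kappa)=\rmO(\mu^2)$, so $\kappa=1+\rmO(\mu^2)$. Thus all Fourier coefficients of $S\bar f$ are $\rmO(\mu)$. The last bound follows from $S\bar f=\bar p+\mu T^2\bar f-(S-1)S\bar f$.
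\end{Proof}

\section{Rigidity --- the linear branch on large disks}

Theorem \ref{t:1} does not see rare defects or slow bending. We now turn it into a local estimate that does.

Fix a radial Schwartz function $\phi\geq0$ with integral one and with $\widehat\phi$ supported in the unit disk. Set $\chi=\phi*\phi>0$ and $\varpi=[x]^{-8}$. An index $L$ denotes the rescaling $\chi_L=L^{-2}\chi(\cdot/L)$. We use three norms,
\[
\|v\|_B^2=L^{-2}\int_{B_L}v^2,\qquad\|v\|_\chi^2=\int\chi_Lv^2,\qquad\|v\|_\varpi^2=\int\varpi_Lv^2,
\]
each bounded by a constant times the next. A \emph{best fit} to $f$ is an element $a$ of $\cM_0$, or later of $\cM_\mu$, that minimizes $\|f-a\|_B$. Then $f-a$ is orthogonal in $L^2(B_L)$ to the infinitesimal motions $(\tau+\vartheta x^\perp)\cdot\nabla a$.

Given $a\in\cM_0$, we choose coordinates in which $a=h$. The weights are then centered at a bounded point, which plays no role. By Poisson summation,
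\begin{equation}\label{e:poisson}
\langle G\rangle_H:=\mathfrak a\sum_{x\in H}\chi_L(x)G(x)=\sum_{\lambda\in\Lambda^*}\cos(\lambda\cdot z_1)\int\chi_LG\,\rme^{-\rmi\lambda\cdot x}.
\end{equation}
For a Helmholtz solution $v$ and large $L$, only $|\lambda|=1$ contributes to $\langle v\rangle_H$. Therefore
\begin{equation}\label{e:exc}
\tfrac23-\|h+v\|_\chi^2=\tfrac43\langle v\rangle_H-\|v\|_\chi^2 .
\end{equation}
We shall compare this quantity with the quadratic form
\[
\cQ(v)=\tfrac43\big\langle v^2+|\nabla v|^2\big\rangle_H-\|v\|_\chi^2 .
\]

\paragraph{Amplitudes.}
Let $L=L_n\to\infty$, and let $v_n$ be real Helmholtz solutions with $\|v_n\|_\varpi\leq C$. Regard $3v_n\rme^{-\rmi k_j\cdot x}$ as a function of $X=x/L$, and pass to a weak limit $\alpha_j(X)$ in $L^2(\varpi)$. The equation gives $k_j\cdot\nabla\alpha_j=0$, so $\alpha_j$ depends only on $k_j^\perp\cdot X$. Expanding the square, we find
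\begin{equation}\label{e:pyth}
\|v_n\|_\chi^2=\tfrac29\int\chi\sum|\alpha_j|^2+\Big\|v_n-\tfrac23\Re\sum\alpha_j(x/L)\rme^{\rmi k_j\cdot x}\Big\|_\chi^2+\rmo(1).
\end{equation}
Moreover, for $i\neq j$ and against Schwartz functions of $X$,
\begin{equation}\label{e:cc}
9v_n^2\,\rme^{-\rmi(k_i+k_j)\cdot x}\to2\alpha_i\alpha_j,\qquad9v_n^2\,\rme^{-\rmi(k_i-k_j)\cdot x}\to2\alpha_i\bar\alpha_j .
\end{equation}
By density, it suffices to check \eqref{e:cc} against products $\eta\eta'$ of band-limited Schwartz functions. The pairing is then the convolution of the Fourier transforms of $\eta v_n$ and $\eta'v_n$, evaluated at $k_i\pm k_j$. These transforms live in annuli of width $\rmO(1/L)$. By transversality, only $\rmO(1/L)$-neighborhoods of $k_i$ and $\pm k_j$ contribute. There, the rescaled transforms are equicontinuous and converge uniformly.

\begin{lemma}[A single crystal]\label{l:single}
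Let $f_n\in K$ and $L_n\to\infty$. Then $\limsup\|f_n\|_\chi^2\leq\frac23$. If $\|f_n\|_\chi^2\to\frac23$, then $\min_{a\in\cM_0}\|f_n-a\|_\chi\to0$.
\end{lemma}
\begin{Proof}
Consider the law of $f_n(x+\cdot)$, with $x$ distributed according to $\chi_L$. Its limit points are translation invariant, so Theorem \ref{t:1} gives the first claim. In the case of equality, they are supported on $\cM_0$. Since $\chi>0$, the same is true for any other integrable weight in place of $\chi$. As $\langle h^3\rangle=\frac49$ and $T(h^2)=\frac23h$, it follows that
\[
\|T(f_n^2)-\tfrac23f_n\|_\chi\to0,\qquad\int F^3\geq cL^2\quad\text{for }F=\phi(\cdot/L)f_n .
\]
If $\xi$, $\xi'$ and $-\xi-\xi'$ lie in the support of $\widehat F$, then $|\xi'-\omega^{\pm1}\xi|\leq C/L$. Schur's test gives
\[
\int F^3\leq CL^{-2}\|\widehat F\|_\infty\|F\|_2^2\leq C\|\widehat F\|_\infty .
\]
Hence $|\widehat F|\geq cL^2$ somewhere. After rotating $f_n$, this happens within $1/L$ of $k_1$, so the amplitude $\alpha_1$ of $f_n$ does not vanish identically.

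By \eqref{e:cc}, $\alpha_1=\bar\alpha_2\bar\alpha_3$, and cyclically. The three moduli therefore agree, and being invariant in two directions they are constant. Hence $|\alpha_j|=1$ and $\alpha_1\alpha_2\alpha_3=1$. Since $\sum k_j^\perp=0$, this is Pexider's equation, and its measurable solutions are $\alpha_j=\rme^{\rmi k_j\cdot(\tau+\vartheta X^\perp)}$. By \eqref{e:pyth}, $f_n$ approaches a translate of $h$ rotated by an angle $\vartheta/L$.
\end{Proof}

\begin{lemma}[Elasticity]\label{l:Q}
Let $L_n\to\infty$, and let $v_n$ be Helmholtz solutions with $\|v_n\|_\varpi\leq1$, orthogonal in $L^2(B_L)$ to the infinitesimal motions of $h$. Then $\liminf\cQ(v_n)\geq0$. If $\cQ(v_n)\to0$, then $\|v_n\|_B\to0$.
\end{lemma}
\begin{Proof}
We have $v^2+|\nabla v|^2=(2+\frac12\Delta)v^2$. In \eqref{e:poisson}, only $|\lambda|\leq2$ occurs, and $2+\frac12\Delta$ acts as $2-\frac12|\lambda|^2$ up to errors $\rmO(1/L)$. The terms with $|\lambda|=2$ thus drop out, and those with $|\lambda|=1$ and $\sqrt3$ are given by \eqref{e:cc}. Write $\alpha_j=a_j+\rmi b_j$, and let $\rho\geq0$ be the limit of the remainder in \eqref{e:pyth}, along a subsequence. Then
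\begin{align*}
\lim\cQ(v_n)&=\tfrac53\lim\|v_n\|_\chi^2+\tfrac4{27}\int\chi\sum_{i<j}(5b_ib_j-a_ia_j)\\
&\geq\tfrac53\rho+\tfrac1{27}\int\chi\Big(10\big(\textstyle\sum b_j\big)^2+6\sum a_j^2\Big).
\end{align*}
If the limit vanishes, then $\rho=0$, $a_j=0$ and $\sum b_j=0$. Since $b_j$ depends only on $k_j^\perp\cdot X$, we get $b_j=k_j\cdot(\tau+\vartheta X^\perp)$. So $v_n$ approaches an infinitesimal motion, and orthogonality gives $\|v_n\|_B\to0$.
\end{Proof}

A perturbation that is small in mean square may still be large along thin rays. The next lemma shows that the constraint controls such perturbations as well.

\begin{lemma}[The constraint]\label{l:site}
For every $\eps>0$ there is $C_\eps$ such that, for all large $L$ and all $v\in K-h$,
\[
\langle v\rangle_H\geq\big\langle v^2+|\nabla v|^2\big\rangle_H-\eps\|v\|_\varpi^2-C_\eps\|v\|_\varpi^4 .
\]
\end{lemma}
\begin{Proof}
Fix $x_0\in H$, and put $N(v)^2=\int[x-x_0]^{-10}v^2$. Call two smooth multipliers $P,P'$ with small supports \emph{transversal} if $\mathrm{supp}\,P\cap\pm\,\mathrm{supp}\,P'=\emptyset$. We claim that there are finitely many transversal pairs such that
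\begin{equation}\label{e:site}
(v-v^2-|\nabla v|^2)(x_0)\geq-\eps N(v)^2-C_\eps\sum_{P,P'}\int_{B_1(x_0)}|Pv\,P'v|^2\qquad(v\in K-h).
\end{equation}
The quantity $N(v)$ controls the derivatives of $v$ near $x_0$. For small $N(v)$, evaluating $1+h+v\geq0$ at $x_0$ and at $x_0-2\nabla v(x_0)$ gives $v(x_0)\geq0$ and $v(x_0)\geq|\nabla v(x_0)|^2-CN(v)^3$. This proves \eqref{e:site} for such $v$.

The remaining $v$ form a compact set. By a covering argument, it suffices to satisfy \eqref{e:site} strictly at each of them. If the spectrum of $v$ contains points $k\neq\pm k'$, then some $Pv\,P'v$ is a nonzero analytic function, and a large $C_\eps$ suffices. Otherwise $v$ is a plane wave, with wave vector $k$.

If $k\notin\Lambda^*$, then $v$ is nonnegative with mean zero on $x_0+\Lambda$, so it vanishes there. Then $x_0$ is a minimum of $1+h+v$, so $\nabla v(x_0)=0$ and $v\equiv0$, which is excluded. If $k\in\Lambda^*$, we may assume by symmetry that $k=k_1$ and $x_0=z_1$. On the line $x_0+tk_1$,
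\[
v=v_0\cos t+v_1\sin t,\qquad1+h=\tfrac13\big(1-\cos\tfrac t2-\sqrt3\sin\tfrac t2\big)^2 .
\]
The zeros of $1+h$ at $t=0$ and $t=4\pi/3$ give $v_0\geq0\geq v_1$. On $[0,\pi]$ we have $1+h\leq\sin^2\frac t2$. Hence $\frac12+(v_0-\frac12)\cos t+v_1\sin t\geq0$ on $[0,\pi]$, and then for all $t$ because $v_1\leq0$. This says that $v_0\geq v_0^2+v_1^2$, and \eqref{e:site} follows.

Now sum \eqref{e:site} over $H$ with weight $\chi_L$. The terms $N^2$ contribute $\rmO(\|v\|_\varpi^2)$. For the last term, take the band-limited function $\eta=\chi*[\cdot]^{-4}$, which is comparable to $[\cdot]^{-4}$. The Fourier transforms of $F=\eta(\cdot/L)Pv$ and $F'=\eta(\cdot/L)P'v$ live in $1/L$-neighborhoods of transversal arcs. These neighborhoods, after any translation and reflection, overlap in area at most $CL^{-2}$. By Cauchy--Schwarz and Plancherel,
\[
L^{-2}\|FF'\|_2^2\leq CL^{-4}\|F\|_2^2\|F'\|_2^2\leq C\|v\|_\varpi^4 ,
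\]
which bounds the sum of the last terms.
\end{Proof}

\begin{proposition}[Coercivity at the bifurcation]\label{p:0}
For every $A>0$, there are $c,L_0>0$ such that the following hold for $L\geq L_0$.
\begin{itemize}
\item[(a)] If $v$ is a Helmholtz solution with $\|v\|_\varpi<\infty$, orthogonal in $L^2(B_L)$ to the infinitesimal motions of $h$, then $\cQ(v)\geq c(A\|v\|_B^2-\|v\|_\varpi^2)$.
\item[(b)] If $h$ is a best fit to $h+v\in K$, then $\frac43\langle v\rangle_H-\|v\|_\chi^2\geq c(A\|v\|_B^2-\|v\|_\varpi^2)$.
\end{itemize}
\end{proposition}
\begin{Proof}
Let $Y$ be either left side, and put $d=\|v\|_B$ and $D=\|v\|_\varpi$. Along any sequence with $L\to\infty$, we claim that $\liminf Y/D^2\geq0$, and that $Y/D^2\to0$ implies $d/D\to0$. For (a) this is Lemma \ref{l:Q}. For (b) with $D\to0$, it follows from Lemmas \ref{l:site} and \ref{l:Q}. For (b) with $D$ bounded below, it follows from \eqref{e:exc} and Lemma \ref{l:single}.

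Consequently, there is $c_1>0$ such that $Y\geq c_1D^2$ whenever $L$ is large and $D^2\leq2Ad^2$. Since $d\leq CD$, this gives the assertion in that range, with a suitable $c$. In the opposite range $c(Ad^2-D^2)\leq-\frac c2D^2$, and $Y\geq-\frac c2D^2$ for large $L$.
\end{Proof}

\section{Rigidity --- past the bifurcation}

We now compare a minimizer with a perfect crystal on each disk of radius $L$. Throughout, $L$ is large and $\mu$ is small depending on $L$. Constants $c,C$ depend on neither.

Let $u=1+f$ be a free minimizer on an arbitrary torus. For each $x$, choose a best fit $a_x\in\cM_\mu$ on $B_L(x)$, measurably and compatibly with the periods. With norms centered at $x$, put
\[
d(x)=\|f-a_x\|_B,\qquad D(x)=\|f-a_x\|_\varpi .
\]
For $a\in\cM_\mu$, let $p_a=V*a\geq0$, so that $p_a(1+a)=0$. Define
\[
R_{a,g}=Sa\,Sg-\mu\,Ta\,Tg-p_ag .
\]
Convolution with $\chi_L$ replaces a function with the periods of $a$ by its mean. In particular, $\chi_L*R_{a,a}=0$. Expanding $\chi_L*(|Sf|^2-\mu|Tf|^2)(x)$ about $a=a_x$ and averaging over $x$, we obtain
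\begin{equation}\label{e:split}
\cE(u)-\bar e=\langle\cX\rangle+2\langle\cD\rangle,
\end{equation}
where, with $v=f-a$,
\[
\cX(x)=\chi_L*\big(2p_au+|Sv|^2-\mu|Tv|^2\big)(x),\qquad\cD(x)=\chi_L*R_{a,f}(x).
\]
We show that $\cX$ is coercive and that $\cD$ is almost a divergence.

\paragraph{Comparing neighboring fits.}
For $a,b\in\cM_\mu$, consider the rigid motions that carry $b$ to $a$. Each rotates by an angle $\vartheta$ and displaces a given point $y$ by a vector $\tau$. Let $\dist_y(a,b)=\min\{1,\inf(|\tau|+L|\vartheta|)\}$. Then
\begin{equation}\label{e:dist}
|a-b|(x)\leq C[(x-y)/L]\,\dist_y(a,b),\qquad
\dist_y(a,b)\leq CL^{-1}\|a-b\|_{L^2(B_{L/2}(y))}.
\end{equation}
The first bound follows from the Lipschitz estimate. For the second, let first $\mu=0$, and suppose that it fails along a sequence $L\to\infty$. The right side then tends to zero. Testing against the modes of $b$ shows that $L\vartheta$ is bounded, modulo symmetries. The squared norm is thus asymptotic to a multiple of $\sum_j\int_{B_{1/2}}|\rme^{\rmi k_j\cdot(\tau+L\vartheta X^\perp)}-1|^2$, so $\dist_y\to0$. Linearizing in $(\tau,L\vartheta)$ gives a contradiction. For fixed $L$, the bound carries over to small $\mu$, since $\bar f\to h$ in $W^{1,\infty}_{\rm loc}$.

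Join $x$ to $x+Lz$ by $\rmO([z])$ equally spaced points $x_i$ at distance at most $L/2$. By \eqref{e:dist}, the normalized $L^2$-norm of $f-a_x$ on $B_L(x+Lz)$ is at most $C[z]\sum_id(x_i)$. Squaring, averaging over $x$, and integrating against $[z]^{-8}$, we find
\begin{equation}\label{e:chain}
\langle D^2\rangle\leq A_0\langle d^2\rangle,
\end{equation}
with a constant $A_0$ independent of $L$, $\mu$ and the torus.

\begin{lemma}[Local coercivity]\label{l:X}
Let $A,c,L_0$ be as in Proposition \ref{p:0}, and fix $L\geq L_0$. For all small $\mu$ and all $f\geq-1$ with $\|f\|_{W^{1,\infty}}\leq C_0$, we have $\cX\geq c\mu(Ad^2-2D^2)$.
\end{lemma}
\begin{Proof}
Suppose this fails at $x=0$ along a sequence $\mu\to0$. Then $D>0$ and $\|Sv\|_\chi^2\leq C\mu D^2$. After a change of coordinates, we may assume that $a\to h$.

If $D$ stays away from zero, then a subsequence of $f$ converges locally uniformly to some $h+v_*\in K$, for which $h$ is a best fit. By Lemma \ref{l:cry}, $\liminf\cX/\mu\geq\frac43\langle v_*\rangle_H-\|v_*\|_\chi^2$. This contradicts Proposition \ref{p:0}(b).

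Now let $D\to0$, and let $v_*$ be a weak limit of $v/D$, so that $\|v_*\|_\varpi\leq1$. The operator $1-S$ is smoothing. With $w=v-Sv$, we therefore have $w/D\to v_*$ in $C^\infty_{\rm loc}$ and $v/D\to v_*$ in $L^2_{\rm loc}$. The limit $v_*$ solves the Helmholtz equation and is orthogonal to the infinitesimal motions of $h$. Also $\|Tv\|_\chi/D\to\|v_*\|_\chi$ and $d/D\to\|v_*\|_B$. It remains to prove that, for every small disk $U$ about a site $x_0\in H$,
\begin{equation}\label{e:hole}
\liminf\frac1{\mu D^2}\int_U\big(2p_au+|Sv|^2\big)\geq\tfrac43\mathfrak a\,(v_*^2+|\nabla v_*|^2)(x_0).
\end{equation}
Indeed, the integrand is nonnegative everywhere. Shrinking $U$ and summing over the sites then gives $\liminf\cX/(\mu D^2)\geq\cQ(v_*)$, which contradicts Proposition \ref{p:0}(a).

Let $\psi=1+a-p_a$ be the corresponding rigid motion of $\bar\psi$. Let $p$ be the bump of $p_a$ in $U$, with mass $\mathfrak m=(\frac23+\rmo(1))\mathfrak a\mu$. Since $p\psi=-p^2$ and $u\geq0$, we have on $U$, for any function $q\geq0$,
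\[
2pu+|Sv|^2=(u-\psi-w)^2+2pw-p^2\geq-2q(\psi+w)-q^2+2pw-p^2 .
\]
Choose $q=(1+\beta)\,p(\cdot-\tau)$ with $\beta=-Dv_*(x_0)$ and $\tau=-2D\nabla v_*(x_0)$. We have $\int p\nabla\psi=0$ and $\int p^2=\rmo(\mathfrak m)$, and $D^2\psi\to\frac12\mathrm{id}$ on the shrinking support of $p$. By Taylor expansion, the integral of the right side is
\begin{align*}
&-\beta^2\int p^2-2\beta\int pw-2\mathfrak m\big(\tfrac14|\tau|^2+D\tau\cdot\nabla v_*(x_0)\big)+\rmo(\mathfrak mD^2)\\
&\qquad=2\mathfrak mD^2\big((v_*^2+|\nabla v_*|^2)(x_0)+\rmo(1)\big).
\end{align*}
This proves \eqref{e:hole}.
\end{Proof}

\begin{lemma}[No stress]\label{l:D}
We have $|\langle\cD\rangle|\leq C\mu L^{-1}\langle D^2\rangle$.
\end{lemma}
\begin{Proof}
Let $\mathsf s$ and $\mathsf t$ be the convolution kernels of $S-1$ and $T$. Both are even. Set
\[
J_{a,g}(y)=\int\Gamma_a(y,z)g(z)\,\rmd z,
\]
\[
\Gamma_a(y,z)=\int_0^1\!\!\int\xi\,\phi_L(y-z+t\xi)\big(\mathsf s(\xi)Sa-\mu\,\mathsf t(\xi)Ta\big)(z-\xi)\,\rmd\xi\,\rmd t .
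\]
Since $p_a=S^2a-\mu T^2a$, the fundamental theorem of calculus in $t$ gives $\nabla\cdot J_{a,g}=\phi_L*R_{a,g}$. Hence
\[
\cD(x)=\int\nabla\phi_L(x-y)\cdot J_{a_x,f}(y)\,\rmd y .
\]
By \eqref{e:stress}, $|\Gamma_a(y,z)|\leq C\mu\varpi_L(y-z)$. The same bound holds for the first and second derivatives of $\Gamma_a$ with respect to the parameters $(\tau,L\vartheta)$ of a rigid motion of $a$ about $y$. This follows after integrating by parts in $\xi$, since all kernels are Schwartz.

We claim that $a\mapsto J_{a,b}$ vanishes to second order at $a=b\in\cM_\mu$. Place the origin at a center of symmetry of $b$. The field $J_{b,b}$ is periodic and band-limited to $|k|\leq1/L$, hence constant. It is also odd, hence zero. Similarly, $J_{\partial_lb,b}$ is constant. For $a=\rme^{\rmi k\cdot x}$ and $g=\rme^{-\rmi k\cdot x}$, one finds
\[
J_{a,g}=\rmi(S\nabla S-\mu T\nabla T)(k)=\tfrac\rmi2\nabla\widehat V(k).
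\]
Thus $J_{\partial_lb,b}=-\frac12\sum_kk_l\nabla\widehat V(k)|b_k|^2=0$ by \eqref{e:stress}. This in turn shows that $J_{x^\perp\cdot\nabla b,b}$ is periodic. It is therefore constant and odd, hence zero. The claim follows.

Writing $f=b+(f-b)$ with $b=a_y$, we conclude that
\[
|J_{a_x,f}(y)-J_{a_y,f}(y)|\leq C\mu\,\dist_y(a_x,a_y)\big(\dist_y(a_x,a_y)+D(y)\big).
\]
By \eqref{e:dist}, $\dist_y(a_x,a_y)\leq C[(x-y)/L]^4D(x)+CD(y)$. Finally, $y\mapsto J_{a_y,f}(y)$ is a bounded periodic function, so its convolution with $\nabla\phi_L$ has mean zero. We may thus subtract it from $J_{a_x,f}(y)$ when computing $\langle\cD\rangle$. The lemma follows from $\int[x/L]^8|\nabla\phi_L|\leq C/L$.
\end{Proof}

\begin{Proof}[ of Theorem \ref{t:2}.]
Part (i) is contained in Lemma \ref{l:cry}. Take $A=4A_0$, and let $c$ be given by Proposition \ref{p:0}. Fix $L$ so large that $2C/L\leq c$ in Lemma \ref{l:D}, and then take $\mu$ small. By \eqref{e:split}, \eqref{e:chain} and Lemmas \ref{l:bd}, \ref{l:X} and \ref{l:D}, every free minimizer on every torus satisfies
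\begin{equation}\label{e:final}
\cE(u)-\bar e\geq cA_0\,\mu\,\langle d^2\rangle .
\end{equation}
Hence $\cE\geq\bar e$ on all periodic densities. If equality holds, then $u$ is a free minimizer and $d\equiv0$. By \eqref{e:dist}, $a_x$ does not depend on $x$, so $f\in\cM_\mu$. Normalizing the mass gives (ii).

For (iii), restrict $\bar u$ to a square of side $\ell$ and extend it periodically. This competitor has energy $\bar e+\rmO(1/\ell)$. By \eqref{e:final} and \eqref{e:chain}, free minimizers satisfy $\cE(u)\to\bar e$ and $\langle D^2\rangle\to0$. Their mean $1-\cE(u)/\nu$ converges to that of $\bar u$, and (iii) follows.
\end{Proof}

\begin{Proof}[ of Corollary \ref{c:sys}.]
Complete the square in $u'$. The energy is at least the scalar energy of $u_1$ for the reduced potential, with equality precisely when $u'=1-V_{22}^{-1}V_{21}(u_1-1)$. For $u_1=u_\mu$, these components have mean one. After rescaling by $\kappa$, they converge uniformly to $1+e_jh>0$, so they are admissible for small $\mu$. Theorem \ref{t:2}(ii) now applies.
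\end{Proof}

\section{Discussion}

We showed that the vertical bifurcation of \cite{SS} does not need a periodic box to produce order. In an isotropic plane, the positivity of the density selects one point of an infinite-dimensional vertical branch, up to rigid motions. Elasticity then keeps the selected crystal perfect as the vacuum opens. Several questions remain.

\paragraph{Dynamics.}
Our results concern ground states. They do not exclude metastable polycrystals for $\mu>0$, and they do not show that the Vlasov flow reaches the crystal. For $\mu<0$, the energy is strictly convex, so no patterned local minimizer survives when the parameter change is reversed.

\paragraph{Other potentials.}
Theorem \ref{t:1} does not involve the potential, whereas our proof of Theorem \ref{t:2} uses the Dirac repulsion, and we expect the theorem to extend to smoother repulsion. Our compactness arguments give no explicit value for $\mu_0$. Potentials such as $\delta$ minus a Gaussian first become unstable at $k=0$. They select no wavelength in an infinite medium and are not covered.

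\paragraph{Higher space-dimension.}
The body-centered cubic wave $\cos x_1\cos x_2+\cos x_2\cos x_3+\cos x_3\cos x_1$ has minimum $-1$ and variance $\frac34$, so it beats hexagonal columns in three dimensions. We do not know whether it is optimal. Spheres carry nontrivial four-term relations, so the proof of Lemma \ref{l:conc} does not apply.

\paragraph{Membranes revisited.}
In Corollary \ref{c:sys}, species with $e_j>0$ gather on the same triangular array of spots as the first species. Species with $e_j<0$ collect on the honeycomb between the spots. Within this model, an arbitrarily small change of interaction strength thus moves the ground state of a large membrane between a mixed state and a regular array of sorted domains.

\end{document}
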